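\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\x}{\times}
\newcommand{\dbar}{\bar{\partial}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\centerline{\Large\bf CLOSING CONTACT BORDERS:}
\bigskip
\centerline{\Large\bf SYMPLECTIC MODELS OF DEGREE ONE}
\vskip 1.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\sc Abstract}
{\small Let $M$ be a closed stably almost complex $2n$-manifold, $n\geq 2$, and
let $w\in H^2(M;\Q)$ satisfy $w^n\neq 0$. We construct a closed symplectic
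manifold with an $n$-connected map of degree one to $M$ that pulls $w$ back to
the symplectic class. For rational symplectic classes, this determines exactly
which integral homology classes are represented by symplectic manifolds and,
below the middle dimension, by symplectic submanifolds. The proof closes an
overtwisted contact border by modifying the manifold along an approximately
holomorphic hypersurface.}

\vskip 1cm

\section{Introduction.} \label{introduction}
Since Donaldson's paper \cite{Do96}, approximately holomorphic sections have
been the main general source of symplectic submanifolds. The method was extended
to bundles of higher rank in \cite{Au97} and to contact manifolds in
\cite{IMP00}. Presas \cite{Pr00} carried it to symplectic manifolds with contact
border and proved a relative Lefschetz theorem there. The symplectic
submanifolds so obtained lie in special classes, dual to $c_r(E\otimes L^k)$ for
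$k$ large.

Two questions stand behind this work. Which homology classes are carried by
symplectic submanifolds? And which topology can a closed symplectic manifold
have? The first has been answered for surfaces in manifolds of dimension at
least six, where positive area is the only condition \cite{Li08}. In general,
L\^e \cite{Le05} wrote a multiple of any even dimensional class as a difference
of two symplectic submanifolds, and asked whether each class of positive volume
has a multiple represented by one. As for the second, it is open whether a closed
almost complex manifold of dimension $2n\geq 6$ with a degree two class $w$,
$w^n\neq 0$, is symplectic; in dimension four this is false \cite{Ta94}. Gompf
\cite{Go95} realized all finitely presented fundamental groups. Fine and Panov
\cite{FP21} showed that every closed oriented manifold of even dimension receives
a map of some positive degree from a symplectic manifold of the same dimension.
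They prescribe neither the degree, nor the symplectic class, nor the homotopy
groups.

We prescribe all three. A map is called $q$-connected if it is bijective on
$\pi_i$ for $i<q$ and surjective on $\pi_q$. Our main result is

\begin{theorem} \label{main_thm}
Let $M$ be a closed connected manifold of dimension $2n\geq 4$ which admits a
stable complex structure. Let $w\in H^2(M;\Q)$ satisfy $w^n\neq 0$, and orient
$M$ by $w^n$. Then there exist a closed symplectic $2n$-manifold $(N,\omega)$ and
an $n$-connected map $f:N\to M$ of degree one such that $[\omega]=f^*w$.
\end{theorem}

By Poincar\'e duality, $f^*$ is an isomorphism in integral cohomology in every
degree other than $n$. Because the degree is one, the realization problem can be
solved without passing to multiples. Call a homology class {\em complex} if it is
the image of the fundamental class of a closed stably almost complex manifold.

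\begin{corollary} \label{steenrod}
Let $X$ be a path connected space, $w\in H^2(X;\Q)$ and $A\in H_{2n}(X;\Z)$,
$n\geq 1$. There are a closed connected symplectic manifold $(N,\omega)$ and a map
$g:N\to X$ with $g_*[N]=A$ and $g^*w=[\omega]$ if and only if $A$ is complex and
$\langle w^n,A\rangle>0$.
\end{corollary}

\begin{corollary} \label{subman}
Let $(X,\omega)$ be a connected symplectic manifold of rational class, with or
without border, and let $0<4n<\dim X$. A class $A\in H_{2n}(X;\Z)$ is represented
by a closed connected embedded symplectic submanifold if and only if it is complex
and $\langle[\omega]^n,A\rangle>0$.
\end{corollary}

Every class has a complex multiple, so this answers L\^e's question in that range.
For the second question we obtain

\begin{corollary} \label{simply}
Let $M$ be as in Theorem \ref{main_thm}, simply connected and of dimension
$2n\geq 6$. There is a closed $(n-1)$-connected topological manifold $P$ such that
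$M\# P$ is homotopy equivalent to a closed symplectic manifold. If $n$ is odd, $P$
can be taken to be a connected sum of copies of $S^n\x S^n$.
\end{corollary}

These results do not settle the existence problem itself. The manifold $N$ has
more homology than $M$ in the middle dimension, and different Pontryagin classes
(Remark \ref{chern}). We also use the rationality of $w$ in an essential way.

The natural first attempt is the $h$-principle of Eliashberg and Murphy
\cite{EMu23}. It produces symplectic manifolds with an overtwisted concave border,
and such a border cannot be filled. We therefore change the border before filling
it. There is an overtwisted sphere with an open book whose monodromy is a
commutator. If the discs normal to its binding are replaced by surfaces of
positive genus, the result bounds a flat symplectic bundle. To make this
replacement, we extend the binding to a symplectic hypersurface $D$, by a variant
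of the construction of \cite{Pr00} in which the border is prescribed. We then
regard each normal disc of $D$ as the cusp $x^p+y^{p+1}=0$, and smooth it to
$x^p+y^{p+1}=a$, where $a$ is a second Donaldson section. This operation has
degree one and preserves the symplectic class. By a relative Lefschetz theorem
for $a$, it is $n$-connected.

Several ingredients come from elsewhere. Fillings that fibre over surfaces of
positive genus, and the use of commutators in them, come from spinal open books
\cite{BV15}. The smoothing of cusps is a symplectic sum \cite{Go95}, for which we
build the form by Thurston's method \cite{Th76}. Topologically it is a version of
Petrie's equivariant maps of degree one \cite{Pe72}. The estimate near the border
uses the idea of Giroux and Mohsen \cite{Gi02} that a derivative of order $k$
dominates those of a Donaldson section. For hypersurfaces with prescribed concave
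border in dimension four see \cite{EG22}, and for hypersurfaces avoiding a given
subset see \cite{AGM01,MT25}.

Section \ref{defini} reduces Theorem \ref{main_thm} to two propositions, by
induction on the dimension. Section \ref{trans} constructs the hypersurfaces and
Section \ref{closing} closes the border. Section \ref{topol} contains the
topological part of the argument and the proofs of the corollaries.

\section{Definitions and results.} \label{defini}

\subsection{Contact borders.} \label{basic}
A {\em cap} is a compact symplectic manifold $V$ whose border $C$ is concave. This
means that $C$ has a collar $(C\x[r_0,r_1],d(r\alpha))$, where $\alpha$ is a
contact form, $r_0>0$ and $\partial V=\{r=r_0\}$. A {\em Liouville cobordism} is a
compact symplectic manifold with a global Liouville field, pointing inwards along
$\partial_-$ and outwards along $\partial_+$. A convex border can be glued to a
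contactomorphic concave one. For this one multiplies the form on the convex side by
a small constant and inserts a piece of the symplectization; we do so without
further mention.

\begin{theorem}[Theorem 1.1 in \cite{EMu23}] \label{EM}
Let $A$ be a compact connected cobordism of dimension $2n\geq 4$ between nonempty
contact manifolds $\partial_\pm A$. Let $\eta$ be a nondegenerate $2$-form on $A$
which is the symplectization form near the boundary. Assume that $\partial_-A$ has
an overtwisted component and, if $n=2$, that $\partial_+A$ has one too. Then $A$ is
a Liouville cobordism between these contact structures, for a symplectic form
homotopic to $\eta$ as an almost symplectic structure relative to the boundary.
\end{theorem}

Fix $n\geq 2$. Let $F$ be the $A_2$ Milnor fibre of dimension $2n-2$, that is, the
plumbing of two copies of $T^*S^{n-1}$. It has connected boundary and handles of
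index at most $n-1$. Let $\delta_1,\delta_2$ be the Dehn twists along the two zero
sections $S_1,S_2$, and put
$$ \phi=[\delta_1^{-1},\delta_1\delta_2]
=\delta_1^{-1}(\delta_1\delta_2)\delta_1(\delta_1\delta_2)^{-1}. $$
By the braid relation, $\phi$ is isotopic to $\delta_1^{-1}\delta_2$. So the open
book $(F,\phi)$ is a negative stabilization of the open book
$(T^*S^{n-1},\delta_2)$ of the standard sphere. It defines a contact sphere $Y$ of
dimension $2n-1$, which is overtwisted. This is classical for $n=2$, and is part of
Theorem 1.1 in \cite{CMP19} for $n\geq 3$. The same applies to $\phi^{-1}$, so sign
conventions for the monodromy will not matter.

\subsection{Normal bordism.} \label{normal}
Let $X$ be a connected finite complex with a base point. Let $L$ be a hermitian line
bundle over $X$, put $l=c_1(L)$, and let $\tau$ be a stable complex vector bundle
over $X$. A {\em $\tau$-structure} on a compact manifold $M$ is a map $g:M\to X$
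together with a stable isomorphism of real bundles $TM\cong g^*\tau$. We change
structures by homotopies freely, and often omit $g^*$. A symplectic form is
{\em compatible} with the structure if the isomorphism is complex linear for a tame
almost complex structure. A stably framed manifold has a $\tau$-structure with $g$
constant. Closed $\tau$-manifolds form bordism groups $\Omega_*(X;\tau)$. The
{\em volume} of $\mathbf{x}=[M]\in\Omega_{2n}(X;\tau)$ is $\langle l^n,[M]\rangle$.

The zero set of a generic section of $L$ defines an operation
$$ e:\Omega_{2n}(X;\tau)\to\Omega_{2n-2}(X;\tau-L), $$
which preserves the volume. To define a second operation, fix $p\geq 2$ and a smooth
function $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. On $\C^2$ put
$$ \psi(x,y)=\beta(|y|)\,x/y,\qquad G(x,y)=x^p+y^{p+1}. $$
If the circle acts on $x,y$ with weights $p+1,p$, then $\psi$ has weight $1$ and $G$
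has weight $p(p+1)$.

\begin{lemma} \label{cusp}
The function $\psi$ is proper on $\{|G|\leq 2\}$. There is $T>0$ such that, for
$|t|\geq T$ and $|a|\leq 2$, the system $\psi=t$, $G=a$ has exactly one solution.
Near it $\psi=x/y$, and $(\psi,G)$ is a local biholomorphism.
\end{lemma}
\noindent{\bf Proof:}
On $\{|G|\leq 2\}$, a bound on $y$ bounds $x$ and $\psi$, while
$|\psi|\sim|y|^{1/p}$ as $y\to\infty$. This gives properness. It also shows that,
for $|t|$ large, the system is equivalent to $|y|>2$, $x=ty$, $y^p(y+t^p)=a$. The last
equation has $p$ roots near $0$ and one simple root near $-t^p$. \hfill$\Box$

\begin{definition} \label{Pi}
Let $M$ be a closed $\tau$-manifold and $\nu=L^k$, $k\geq 1$. Given sections $s$ of
$\nu$ and $a$ of $\nu^{p(p+1)}$ over $M$, with $|a|<2$, put
$$ M^\sharp=\{(x,y)\in\nu^{p+1}\oplus\nu^p:\ \psi(x,y)=s,\ G(x,y)=a\}, $$
and let $f:M^\sharp\to M$ be the projection. When the equations are transverse, their
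linearization gives $M^\sharp$ a structure for the bundle
$$ \tau^\sharp=\tau+\nu^{p+1}+\nu^p-\nu-\nu^{p(p+1)}. $$
We set $\Pi_{k,p}[M]=[M^\sharp]\in\Omega_{*}(X;\tau^\sharp)$.
\end{definition}

The set $M^\sharp$ is compact by Lemma \ref{cusp}, and generic sections give
transverse equations. Applying the construction to bordisms shows that $\Pi_{k,p}$ is
well defined. Over $\{|s|\geq T\}$ the map $f$ is an orientation preserving
diffeomorphism. Hence $\Pi_{k,p}$ preserves the underlying class in $H_*(X;\Z)$. It
commutes with $e$, since both compositions are represented by the solutions of the
same three equations. The letter $\Pi$ will denote a finite composition of operations
$\Pi_{k,p}$.

\subsection{Proof of Theorem \ref{main_thm}.}
A {\em symplectic representative} of a bordism class is a closed connected
representative with a compatible symplectic form in the class $l$. We prove the
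following more precise statement.

\begin{theorem} \label{precise}
Let $\mathbf{x}\in\Omega_{2n}(X;\tau)$, $n\geq 1$, have positive volume.
\begin{enumerate}
\item Some class $\Pi\mathbf{x}$ has a symplectic representative whose map to $X$ is
$(n-1)$-connected.
\item If $n\geq 2$, there are a closed symplectic manifold $(N,\omega)$ and an
$n$-connected map $g:N\to X$ such that $[\omega]=g^*l$ and $g_*[N]$ is the homology
class of $\mathbf{x}$. If $n$ is odd, $N$ has a structure, not necessarily compatible,
which represents some $\Pi\mathbf{x}$.
\end{enumerate}
\end{theorem}

In Subsection \ref{model} we construct a compact stably framed $2n$-manifold $R$,
depending only on $n\geq 2$. Its boundary is a union of $m\geq 1$ copies of $Y$, and is
convex for a compatible symplectic form defined near it. A {\em marked cap} is a
connected cap $V$ whose border is $m$ copies of $Y$, with a map $g:V\to X$ such that
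$[\omega]=g^*l$ and $g$ sends the border to the base point. It defines a class in
$H_{2n}(X;\Z)$. A $\tau$-structure on $V\cup R$ is always understood to extend $g$ and
the framing of $R$.

\begin{proposition} \label{close}
Let $V$ be a marked cap of dimension $2n\geq 4$. There are a closed connected
symplectic manifold $N$ and a map $N\to X$, with symplectic class $l$ and with the same
class in $H_{2n}(X;\Z)$ as $V$, such that:
\begin{enumerate}
\item A $\tau$-structure on $V\cup R$ induces a structure on $N$ which represents
$\Pi_{k,p}[V\cup R]$ for some $k,p$. If the former is compatible on $V$, the latter is
compatible.
\item If $V\to X$ is $q$-connected, with $1\leq q\leq n$, then so is $N\to X$.
\end{enumerate}
\end{proposition}

\begin{proposition} \label{caps}
Let $\mathbf{x}\in\Omega_{2n}(X;\tau)$, $n\geq 2$. Suppose that $e(\mathbf{x})$ has a
symplectic representative $H$ whose map to $X$ is $(n-2)$-connected.
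\begin{enumerate}
\item We have $\mathbf{x}=[V\cup R]$, where $V$ is a marked cap with a compatible
structure and $V\to X$ is $(n-1)$-connected.
\item There is a marked cap $V$ with the homology class of $\mathbf{x}$ such that
$V\to X$ is $n$-connected. If $n$ is odd, $V\cup R$ has a structure representing
$\mathbf{x}$.
\end{enumerate}
\end{proposition}

These are proved in Sections \ref{closing} and \ref{topol}. We assume them for now.

\medskip
\noindent{\bf Proof of Theorem \ref{precise}:}
Let $n=1$, and represent $\mathbf{x}$ by a connected surface $M$. In Definition
\ref{Pi} take $k=1$, let $s$ be a large multiple of a fixed transverse section, and let
$a$ be constant and nonzero near its zeros. Then $M^\sharp$ is obtained by replacing a
fixed number of discs by framed surfaces, which we may map to points. Framed surgery
reduces each of these to genus at most one. So $\Pi_{1,p}\mathbf{x}$ has a connected
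representative whose Euler characteristic $\chi$ is bounded below independently of $p$.
Its Chern number is $c_1=\langle c_1(\tau)-p(p-1)l,[M]\rangle$. Thus $c_1\leq\chi$ for
$p$ large, and both numbers are even. Take connected sums with framed null-bordant tori
until $c_1=\chi$. A stable complex structure on a closed connected oriented surface is
determined by $c_1$. So an area form in the class $l$ is now compatible.

Let $n\geq 2$. By induction some class $\Pi e(\mathbf{x})=e(\Pi\mathbf{x})$ has a
symplectic representative with $(n-2)$-connected map. Apply Proposition \ref{caps} to
$\Pi\mathbf{x}$, and Proposition \ref{close} to each of the two caps obtained.
\hfill$\Box$

\medskip
Theorem \ref{main_thm} is part (2) with $X=M$, $\tau=TM$ and $\mathbf{x}$ the class of
the identity. We choose $L$ so that $l$ is a positive multiple of $w$, and rescale
$\omega$ at the end.

\section{Achieving transversality with prescribed border.} \label{trans}
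We call a section of a complex line bundle over a symplectic manifold {\em positive} if
it vanishes transversely along a symplectic submanifold, and its derivative preserves
the orientation of the symplectic normal planes. This holds whenever
$|\dbar s|<|\partial s|$ along the zero set, for a compatible almost complex structure
\cite{Do96}.

In this section $V$ is a cap of dimension $2n\geq 2$. We scale $\alpha$ so that the
collar is $C\x[r_0,r_1]$ with $r_0<1<r_1$, and put $\xi=\ker\alpha$. The bundle $L$ over
$V$ has a unitary connection of curvature $-2\pi i\omega$. On the collar it is
trivialized, and $\nabla=d-2\pi i\,r\alpha$.

\begin{theorem} \label{hat}
Let $h:C\to\C$ vanish transversely along a contact submanifold $K$, possibly empty.
Assume that the Reeb field is tangent to $K$, and that $dh$ preserves the orientation of
the symplectic complement of $\xi_K=\xi\cap TK$ in $\xi$. Extend $h$ to the collar
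independently of $r$. Then, for all large $k$:
\begin{enumerate}
\item $L^k$ has a positive section $s$ which, near the border, is the product of $h$
and a positive function.
\item If $h\equiv 1$, then moreover $V$ is obtained from a tubular neighborhood of
$s^{-1}(0)$ by attaching cells of dimension at least $n$.
\end{enumerate}
\end{theorem}

\subsection{Approximately holomorphic sections.}
Choose a compatible $J$ on $V$ with the following properties on the collar. It is
independent of $r$, preserves $\xi$ and sends $\partial_r$ to the Reeb field. Along $K$
it preserves $\xi_K$ and its complement, and makes $dh$ complex linear. The hypotheses
on $h$ allow this. It follows that
\begin{equation} \label{hbounds}
|\dbar h|=O(|h|),\qquad |h|+|dh_{|\xi}|\geq c>0 .
\end{equation}
The function $\gamma=\exp(-\pi k(r^2-1))$ is a holomorphic section of $L^k$ over the
collar, because
\begin{equation} \label{gauss}
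\nabla\gamma=-2\pi k r\,\gamma\,(dr+i\alpha)
\end{equation}
is of type $(1,0)$.

A section $\sigma$ of $L^k$ is {\em $\eta$-transverse} along a subspace $E$ of a tangent
space if, at that point, either $|\sigma|\geq\eta$ or $k^{-1/2}\nabla\sigma_{|E}$ has a
right inverse of norm at most $\eta^{-1}$. We need sections $\sigma=\sigma_k$ satisfying
\begin{equation} \label{AH}
|\nabla^j\sigma|=O(k^{j/2})\quad(j\leq 2),\qquad
|\nabla^j\dbar\sigma|=O(k^{j/2})\quad(j\leq 1).
\end{equation}
They must be $\eta$-transverse, with $\eta>0$ independent of $k$, in three senses: along
$TV$ on $V$, along $\xi$ on $C\x\{1\}$, and along $\xi_K$ on $K\x\{1\}$.

Their existence follows from known results. A sequence satisfying (\ref{AH}) can be made
uniformly transverse on a given compact set, by adding a sequence which satisfies
(\ref{AH}) with arbitrarily small constants (\cite{Do96,Au97}, and
\cite[Subsection 2.4]{Pr00} for open manifolds). Mohsen's relative theorem \cite{Mo13}
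says the same for transversality along the tangent spaces of a given compact
submanifold. Moreover, under (\ref{AH}), uniform transversality along a real hyperplane
of a complex subspace implies it along the complex hyperplane that it contains
\cite[Section 2.1]{Mo13}. Apply these results in turn to $K\x\{1\}$, $C\x\{1\}$ and $V$,
with each perturbation small enough to preserve the earlier estimates.

\subsection{Proof of Theorem \ref{hat}.}
Fix a cut-off function $\chi_0$ on $V$ which vanishes near the border and equals $1$
outside $\{r\leq(r_0+1)/2\}$. Fix another, $\chi_1$, supported in the collar and equal to
$1$ for $r\leq(1+r_1)/2$. Put
$$ s=\chi_0\sigma+\chi_1\gamma h. $$
We claim that there is $\eta'>0$ such that, for $k$ large,
\begin{equation} \label{unif}
|s|+k^{-1/2}|\nabla s|\geq\eta'\quad\mbox{on } V.
\end{equation}
Otherwise there are points $x_k$, for a sequence $k\to\infty$, at which $s=o(1)$ and
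$\nabla s=o(k^{1/2})$. Outside $\{r\leq 1+k^{-2/3}\}$, the section $s-\sigma$ and its
derivative tend uniformly to zero. Since $\sigma$ is transverse, $x_k$ lies in
$\{r\leq 1+k^{-2/3}\}$ for $k$ large. There $\chi_1=1$, so
$\nabla(\gamma h)=O(k^{1/2})$ at $x_k$. Evaluating on $\partial_r$ and on $\xi$, and
using (\ref{gauss}), we find
\begin{equation} \label{small}
\gamma h=O(k^{-1/2}),\qquad \gamma\,dh_{|\xi}=O(k^{1/2})\qquad\mbox{at } x_k.
\end{equation}
By (\ref{hbounds}), $\gamma(x_k)=O(k^{1/2})$, which forces $r\geq 1-k^{-2/3}$. So $x_k$
is at distance $o(k^{-1/2})$ from its projection $y_k\in C\x\{1\}$, and $\chi_0=1$ near
it. Hence
\begin{equation} \label{cancel}
\sigma=o(1),\qquad \nabla\sigma_{|\xi}+\gamma\,dh_{|\xi}=o(k^{1/2})\qquad\mbox{at } x_k.
\end{equation}
By (\ref{AH}), $\sigma$ and $k^{-1/2}\nabla\sigma$ vary by $o(1)$ over distances
$o(k^{-1/2})$. If $n=1$, then $\xi=0$ and transversality at $y_k$ is already
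contradicted. Otherwise, transversality along $\xi$ and (\ref{cancel}) give
$\gamma(x_k)\geq c'k^{1/2}$ for some $c'>0$. Then $h(y_k)=O(1/k)$ by (\ref{small}). So
$K$ is nonempty, and $y_k$ is at distance $O(1/k)$ from a point $z_k\in K\x\{1\}$.

Carry the unit vectors of $\xi_K$ from $z_k$ to $x_k$, using local frames of $\xi$ that
are independent of $r$. On the resulting vectors $dh=O(1/k)$, and so
$\gamma\,dh=o(1)$. By (\ref{cancel}) we get $\sigma=o(1)$ and
$\nabla\sigma_{|\xi_K}=o(k^{1/2})$ at $z_k$. This contradicts transversality along
$\xi_K$, and proves (\ref{unif}).

At a zero of $s$ we have $\chi_1\gamma|h|\leq|\sigma|$. So (\ref{hbounds}) gives
$\chi_1\gamma\,\dbar h=O(1)$ there. Since $\gamma$ is holomorphic, and exponentially small
where $d\chi_1\neq 0$, we obtain $\dbar s=O(1)$ on the zero set. Together with
(\ref{unif}), this proves (1).

For (2) we follow the Morse theoretic argument of \cite{Do96}. When $h\equiv 1$, the
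bounds $\dbar s=O(1)$ and $\nabla\dbar s=O(k^{1/2})$ hold everywhere. Away from the zero
set put $u=-\log|s|^2$ and $\theta=\nabla s/s$. Then $du=-2\,{\rm Re}\,\theta$ and
$d\theta=-2\pi ik\omega$, so that
$$ -d(du\circ J)=4\pi k\,\omega+4\,{\rm Im}\,d(\dbar s/s). $$
At a critical point of $u$ we have $|\partial s|=|\dbar s|=O(1)$. Hence $|s|\geq\eta'/2$
by (\ref{unif}), and the last term above is $O(k^{1/2})$. Evaluating on $(v,Jv)$ gives
${\rm Hess}\,u(v,v)+{\rm Hess}\,u(Jv,Jv)>0$ for $v\neq 0$. A subspace on which the Hessian
is nonpositive therefore contains no complex line, and has dimension at most $n$. After a
small perturbation, $-u$ is a Morse function with all indices at least $n$. It tends to
$-\infty$ along $s^{-1}(0)$, and the border is its maximal level, which is regular. This
proves (2). \hfill$\Box$

\section{Closing the border.} \label{closing}

\subsection{Local models.} \label{model}
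Let $(\hat F,\lambda_F)$ be the completion of $F$. Let $\varrho$ be the radial coordinate
on its end, normalized so that the twists are supported in the interior part
$\{\varrho<1\}$. Consider a flat $\hat F$-bundle over a surface with an area form, whose
holonomy lies in the group generated by $\delta_1,\delta_2$. It carries a symplectic form
which is locally a product, and its part $\{\varrho\geq 1\}$ is a global product.

Let $\hat Q$ be the union of $\{\varrho>1\}\x\C$ and the flat bundle over
$\C\setminus\{1\}$ with holonomy $\phi$. Write $z$ for the coordinate in $\C$, and
$\lambda_\C$ for the radial Liouville form. We have $\phi^*\lambda_F=\lambda_F+db$, with
$b$ supported in $\{\varrho<1\}$. So the symplectic form of $\hat Q$ has the primitive
$$ \lambda=\lambda_F+d(\chi b)+\lambda_\C, $$
where $\chi$ is a function of $\arg(z-1)$ which goes from $0$ to $1$ in one turn. The
$\C$-component of the Liouville field differs from the radial field by $O(1/|z|)$. So, for
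$Z_0$ large, this field is outwardly transverse to the boundary of
$\{\varrho\leq 2,\ |z|\leq Z_0\}$. After rounding the corner, this boundary is the usual
model of the contact manifold $Y$ of the open book $(F,\phi)$. The binding is
$K=\{\varrho=2,\ z=0\}$. Near it $\lambda=\lambda_F+\lambda_\C$, so the function $h=z$
satisfies the hypotheses of Theorem \ref{hat}.

The region enclosed by $Y$ is not compact, since $\{\varrho\leq 1\}\x\{1\}$ is missing.
Remove a small neighborhood of the missing set, and call $Q$ the resulting compact
manifold. It has outer boundary $Y$ and an inner boundary on which $z$ is close to $1$. It
contains the fibre $F_0=\{\varrho\leq 2,\ z=0\}$.

Now let $\Sigma$ be a surface of genus at least one with one end. The loop around the end
is the product of the commutators of the standard pairs of generators of $\pi_1(\Sigma)$.
Send the first pair to $\delta_1^{-1},\delta_1\delta_2$, and the other generators to the
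identity. This defines a flat bundle $\hat W\to\Sigma$ whose holonomy around the end is
$\phi$.

\begin{lemma} \label{framing}
There is a stable complex trivialization $\Phi$ of $T\hat F$ which $\delta_1$ and $\delta_2$
preserve up to homotopies supported in $\{\varrho<1\}$.
\end{lemma}
\noindent{\bf Proof:}
A Milnor fibre has stably trivial tangent bundle; start with any trivialization. The
obstruction for $\delta_i$ lies in the compactly supported $K$-group $K^{-1}_c(T^*S_i)$.
This group vanishes if $n-1$ is even. If $n-1$ is odd, restriction to a cotangent fibre
identifies it with $\pi_{n-1}(U)=\Z$. The twist changes a fibre by plus or minus the zero
section. So multiplying $\Phi$ by a map $v:\hat F\to U$ changes the obstruction by
$\pm[v_{|S_i}]$. Since $\hat F\simeq S_1\vee S_2$, both obstructions can be cancelled.
\hfill$\Box$

\medskip
The surface $\Sigma$ retracts to a graph. So Lemma \ref{framing} stably trivializes the
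vertical tangent bundle of $\hat W$, in such a way that the trivialization is $\Phi$ on
$\{\varrho\geq 1\}$. We make this choice once in genus one, and pull it back to higher genus
by collapsing the other handles. Its restriction over the end trivializes the vertical bundle
of the mapping torus of $\phi$, and hence that of $\hat Q$. We call all these trivializations
$\Phi$. Together with $\partial_z$, this gives a stable framing of $Q$.

The framed bordism groups in dimensions $2n-1$ and $2n$ are finite; let $j$ and $j'$ be their
orders. The inner boundaries of $j$ copies of $Q$ together bound a framed manifold. Gluing it in
gives a framed manifold $R_0$. We define $R$ as the disjoint union of $j'$ copies of $R_0$, so
that $m=jj'$. We extend $z$ to $R$ without new zeros, in the same way on each copy of $R_0$.

\subsection{Smoothing cusps along a hypersurface.} \label{smoothing}

\begin{proposition} \label{insertion}
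Let $M$ be a closed manifold with a symplectic form $\omega$ on an open set $O$. Let $s$ be a
section of a hermitian line bundle $\nu$ whose zero set $D$ lies in $O$, and which is positive
there. Let $a$ be a positive section of $\nu^{p(p+1)}$ over $D$, with $|a|\leq 1$.

After modifying $s$ without changing $D$, and extending $a$ to $M$, the equations of Definition
\ref{Pi} are transverse, and $f:M^\sharp\to M$ is a diffeomorphism outside a thin tubular
neighborhood $U$ of $D$. Moreover $f^{-1}(O)$ has a symplectic form $\omega^\sharp$ such that:
\begin{enumerate}
\item $\omega^\sharp-f^*\omega$ has a primitive supported in $f^{-1}(U)$.
\item If $\nu=L^k$ and $\omega$ is compatible with a $\tau$-structure on $M$, then
$\omega^\sharp$ is compatible with the induced structure on $M^\sharp$.
\item Suppose that near a compact domain $D_0\subset D$ the manifold is a symplectic product of
$D$ and a disc in $\C$, and that $s=z$, $a=1$ in a unitary trivialization of $\nu$. Then over
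$D_0$ the disc is replaced by a surface of genus $p(p-1)/2$, and $\omega^\sharp$ is a product
form.
\end{enumerate}
\end{proposition}
\noindent{\bf Proof:}
{\em Step 1: making $a$ holomorphic.}
Let $B=a^{-1}(0)$. Choose a tubular projection onto $B$ in $D$ whose fibres are tangent to the
symplectic normal planes. Near $B$, identify $\nu^{p(p+1)}$ with the pull-back of its
restriction to $B$. Then $a$ identifies a neighborhood of $B$ with a neighborhood of the zero
section of that restriction, and becomes the tautological section.

A connection over $B$ and a compatible almost complex structure on $B$ define an almost complex
structure on this neighborhood. For it and the pull-back connection, $\dbar a=0$. It is tame near
$B$, because $a$ is positive. Extend it to a tame structure $J$ on $D$. With a cut-off function,
patch the pull-back connection to the connection on $D\setminus B$ for which $a$ is parallel. Now
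$\dbar a=0$ on all of $D$. Replace this connection by the unitary one with the same $(0,1)$-part.
It induces a unitary connection on $\nu_{|D}$, and hence almost complex structures $J$ on the total
spaces of $\nu$ and $\nu^{p+1}\oplus\nu^p$ over $D$. We write $\pi$ for their projections. The set
$$ Z=\{G(x,y)=a\}\subset(\nu^{p+1}\oplus\nu^p)_{|D} $$
is a $J$-complex submanifold. It is cut out transversely: $dG$ vanishes only at $x=y=0$, where
$a=0$ and $\nabla a$ is onto.

{\em Step 2: the manifold $M^\sharp$.}
Let $t$ be the fibre coordinate and $\vartheta$ the angular connection form of $\nu_{|D}$. The
unitary part of $\nabla s$ identifies the normal bundle of $D$ with $\nu$. By the symplectic
neighborhood theorem, $\omega=\pi^*\omega_D+\frac12 d(|t|^2\vartheta)$ near $D$. We can change $s$
near $D$, without creating zeros, so that $s=t$ there. Now multiply $s$ and $t$ by a large
constant. With $T$ as in Lemma \ref{cusp}, the set $U=\{|s|\leq 4T\}$ becomes a thin tube on which
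$$ \omega=\pi^*\omega_D+c\,d(|t|^2\vartheta), $$
with $c>0$ as small as we like. This form tames $J$. Extend $J$ to a tame structure on $O$. Extend
$a$ to $U$ by pull-back, and then to $M$ with $|a|\leq 1$.

Over $\{|s|\geq T\}$ the equations are transverse and $f$ is a diffeomorphism, by Lemma \ref{cusp}.
Over $U$ they read $t=\psi(x,y)$, $G(x,y)=a$. So they are transverse, and they identify $f^{-1}(U)$
with $Z\cap\{|\psi|\leq 4T\}$. On the overlap the transition map is $t=x/y$, which is
$J$-holomorphic. Thus $f^{-1}(O)$ inherits an almost complex structure $J^\sharp$.

{\em Step 3: the symplectic form.}
Let $\rho$ be a smooth function of $|t|$ which vanishes on $[0,2T]$, has positive derivative on
$(2T,4T]$, and equals $|t|^2$ on $[3T,4T]$. Put
$$ \omega_1=\pi^*\omega_D+c\,d(\rho\,\vartheta) $$
on $f^{-1}(U)$, and $\omega_1=\omega$ elsewhere. Where $2T<|t|\leq 4T$, the horizontal and vertical
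spaces are $\omega_1$-orthogonal, and $\omega_1$ tames $J^\sharp$ on each of them since $c$ is small.
Where $|t|\leq 2T$, we have $\omega_1=\pi^*\omega_D$, and $\pi:Z\to D$ is holomorphic. Therefore
$\omega_1(v,J^\sharp v)\geq 0$. For $v\neq 0$, equality holds only if $|t|\leq 2T$ and $d\pi(v)=0$.

Using the connection, extend the radial Liouville forms of the fibres of $\nu^{p+1}\oplus\nu^p$ to a
$1$-form $\mu$ on the total space. Let $\kappa(|t|)$ be a cut-off function equal to $1$ on $[0,3T]$
and to $0$ near $4T$. Then $d(\kappa\mu)(v,J^\sharp v)>0$ on all the vectors $v\neq 0$ for which
equality held above. By compactness,
$$ \omega^\sharp=\omega_1+\epsilon\,d(\kappa\mu) $$
tames $J^\sharp$ for small $\epsilon>0$. It is closed, so it is symplectic. Property (1) holds with
the primitive $c(\rho-|t|^2)\vartheta+\epsilon\kappa\mu$.

In the situation of (3), the connection of Step 1 is trivial near $D_0$, and the neighborhood theorem
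can be applied relative to the given product chart. Over $D_0$ the manifold $Z$ is then the product
with the curve $x^p+y^{p+1}=1$, which has genus $p(p-1)/2$ and one end. The forms $\rho\vartheta$ and
$\kappa\mu$ are pulled back from this curve. This proves (3).

{\em Step 4: compatibility.}
Extend the connection of $\nu$ to $U$ by pull-back, and then to $M$. The structure of $M^\sharp$ is
defined by the surjection
$$ S:TM\oplus(\nu^{p+1}\oplus\nu^p)\to\nu\oplus\nu^{p(p+1)},\qquad
S=(d\psi-\nabla s,\ dG-\nabla a), $$
whose kernel is $TM^\sharp$. Let $\kappa'(|s|)$ be a cut-off function equal to $0$ on $[0,T]$ and to
$1$ on $[2T,\infty)$. Deform $S$ linearly to
$$ S'=(\kappa'd\psi-\kappa\nabla s,\ dG-\kappa\nabla a). $$
All the maps in this homotopy are onto. Where $|s|\leq 3T$, the $t$-direction covers the first
summand and $dG-\nabla a$ covers the second; the kernel projects isomorphically to $TZ$. Where
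$|s|\geq 2T$, the map $(d\psi,dG)$ is invertible; the kernel projects isomorphically to $TM$. On the
overlap the homotopy is constant. So all the kernels are identified with $TM^\sharp$.

Over $O$ the map $S'$ is complex linear, since $d\psi$ is so where $\kappa'\neq 0$, and $\nabla s$,
$\nabla a$ are so on $U$. The complex structure on its kernel is $J^\sharp$. This proves (2).
\hfill$\Box$

\subsection{Construction of the closed manifold.} \label{global}
We now prove Proposition \ref{close}, except for part (2).

Glue $m$ copies of $Q$ to the marked cap $V$. We obtain a symplectic domain in the closed manifold
$M=V\cup R$. The bundle $L$ is trivialized near $R$, where we may take $g$ constant. Since
$[\omega]=l$ and $H^1(Y;\R)=0$, it has a connection over $V$ of the kind required in Section
\ref{trans}.

Apply Theorem \ref{hat} with $h=z$ on each component of the border. We obtain a positive section $s$
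of $\nu=L^k$ over $V$. Its zero set $D^\circ$ is a cap whose border is $m$ copies of $K$. Multiplying
$s$ by a nowhere vanishing function, we may assume that $s=z$ near the border. Extend it by $z$ over
$R$. Its zero set is now the closed symplectic hypersurface
$$ D=D^\circ\cup(m\mbox{ copies of }F_0). $$
Apply Theorem \ref{hat} again, to the cap $D^\circ$, with $h\equiv 1$ and exponent $kp(p+1)$ for $p$
large. After multiplication by a positive function, we obtain a positive section $a$ of
$\nu^{p(p+1)}$ over $D$, with $|a|\leq 1$ and with $a=1$ near the copies of $F_0$.

Now apply Proposition \ref{insertion}. We can keep $s$ equal to a constant multiple of $z$ on $R$, and
extend $a$ by $1$ over $R$. Put $V^\sharp=f^{-1}(V)$. By part (3), the effect on each copy of $Q$ is to
replace the base $\C$ by a surface $\Sigma$ of positive genus with an area form. This surface agrees
with $\C$ outside a small disc around $0$.

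Consider the flat bundle $\hat W$ over this surface $\Sigma$. It coincides symplectically with the
modified $\hat Q$ on the set
$$ \{\varrho>1\}\cup\{|z|>2\}. $$
Indeed, on the first part both are products with $\Sigma$, and on the second both are the flat bundle
with holonomy $\phi$. The corresponding boundary component of $V^\sharp$ lies in this set. It bounds a
compact domain $W\subset\hat W$, namely $\{\varrho\leq 2,\ |z|\leq Z_0\}$ with its corner rounded.
Therefore
$$ N=V^\sharp\cup(m\mbox{ copies of }W) $$
is a closed connected symplectic manifold. We map it to $X$ by $g\circ f$ on $V^\sharp$ and by the
constant map on each $W$. Since $f$ has degree one, $N$ and $V$ define the same homology class.

The domain $W$ is an $F$-bundle over a surface with boundary. So it has a handle decomposition with
indices at most $n$, and
\begin{equation} \label{Wconn}
(W,\partial W)\mbox{ is $(n-1)$-connected.}
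\end{equation}

We check the symplectic class. It equals $l$ on $V^\sharp$, by Proposition \ref{insertion}(1). If
$n\geq 3$, then $H^2(N,V^\sharp;\R)=0$ by (\ref{Wconn}), and we are done. Let $n=2$. The symplectic form
of $W$ is exact, because the holonomy is exact and the base retracts to a graph. So the class equals $l$
on $W$ as well. The manifold $\partial W$ is the union of the exterior of the knot $K\subset S^3$ and the
product of $K$ with a surface, whose boundary is glued to the meridian. Hence
$H_1(\partial W)=H_1(\Sigma)$, and $H^1(W;\R)\to H^1(\partial W;\R)$ is onto. The Mayer--Vietoris sequence
now gives $[\omega]=l$ on $N$.

Finally, suppose that $M$ has a $\tau$-structure. Then $M^\sharp=V^\sharp\cup f^{-1}(R)$ represents
$\Pi_{k,p}[M]$. Over $Q$ the equations of $M^\sharp$, and the homotopy of Step 4, involve only $z,x,y$. So
near $\partial V^\sharp$ the structure is the sum of $\Phi$ and a stable complex framing of $\Sigma$. The
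same formula defines a compatible framing of $W$. This gives $N$ a structure, which by Proposition
\ref{insertion}(2) is compatible if the original one was so on $V$. The manifold $N$ is obtained from
$M^\sharp$ by $j'$ identical replacements of framed pieces, one for each copy of $R_0$. Therefore
$[N]-[M^\sharp]$ is the image of $j'$ times a framed bordism class of dimension $2n$, which is zero. This
proves part (1). \hfill$\Box$

\section{Topological considerations.} \label{topol}

\subsection{Connectivity.}
We prove part (2) of Proposition \ref{close}, keeping the notation above.

Let $Z^\circ$ be the part of $Z$ over $D^\circ$. Over a small tubular neighborhood of $B=a^{-1}(0)$, it is a
bundle over $B$ with contractible fibre $\{|G|\leq\epsilon\}$. So the projection $Z^\circ\to D^\circ$ is a
homotopy equivalence there. Away from $B$ it is a fibre bundle with connected fibre $\Sigma$. By Theorem
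\ref{hat}(2), $D^\circ$ is obtained from the neighborhood of $B$ by attaching cells of dimension
$i\geq n-1$. Up to homotopy, the cone on $\Sigma$ is obtained from $\Sigma$ by attaching $2$-cells. So an
$i$-cell of $D^\circ$ contributes only cells of dimension $i+2\geq n+1$ to the mapping cylinder of the
projection, relative to $Z^\circ$. Hence $Z^\circ\to D^\circ$ is $n$-connected.

The inclusions $f^{-1}(U\cap V)\subset Z^\circ$ and $D^\circ\subset U\cap V$ are homotopy equivalences, the
first by Lemma \ref{cusp}. Also $f$ is a diffeomorphism outside the interior of $U$. It follows that
$V^\sharp\to V$ is $n$-connected, and so $V^\sharp\to X$ is $q$-connected. This map factors through $N$. By
(\ref{Wconn}), $\pi_i(V^\sharp)\to\pi_i(N)$ is onto for $i\leq n-1$. Thus $\pi_i(N)\to\pi_i(X)$ is injective
for $i<q$ and surjective for $i\leq q$. \hfill$\Box$

\subsection{Construction of the caps.}
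Let $A$ be a compact connected $2n$-manifold with a stable complex structure, induced near $\partial A$ by an
almost complex structure. The fibre of $SO(2n)/U(n)\to SO/U$ is $(2n-2)$-connected and has $\pi_{2n-1}=\Z$. So
there is a single obstruction $o(A)\in\Z$ to extending the almost complex structure within the given stable
class. For a closed manifold it equals $(\chi-c_n)/2$; see \cite{Th67}. Consequently, connected sum with a
closed stably almost complex manifold $P$ changes $o(A)$ by
$$ \Delta(P)=(\chi(P)-2-c_n[P])/2. $$
With their bounding framings, $\Delta(S^n\x S^n)=(-1)^n$ and $\Delta(S^{n-1}\x S^{n+1})=(-1)^{n-1}$.

\begin{lemma} \label{summand}
For $n\geq 2$ there is a closed $(n-1)$-connected stably almost complex $2n$-manifold $P_n$, with stable bundle
trivial off a point, such that $(-1)^n\Delta(P_n)<0$. For $n$ odd we can take $P_n=S^{2n}$.
\end{lemma}
\noindent{\bf Proof:}
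If $n$ is odd, $\pi_{2n}(BO)$ is finite. So $S^{2n}$ has a stable complex structure with $c_n<0$. If $n=2$, take a
K3 surface.

Let $n\geq 4$ be even. For suitable $d>0$ there is a closed smooth $(n-1)$-connected almost parallelizable manifold
with intersection form $dE_8$ (see \cite{Br72}). Its stable tangent bundle is pulled back from $S^{2n}$. After
doubling $d$, it is the pull-back of a complex bundle, and then $p_{n/2}=\pm 2c_n$. The coefficient of $p_{n/2}$ in
the signature formula is $(2^n-2)\zeta(n)/\pi^n\leq 1/3$. Hence $|c_n|\geq 12d>8d=\chi-2$. Choose the orientation
for which $c_n>0$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{caps}:}
Let $E$ be the disc bundle of $L$ over $H$, and let $S(L)$ be the circle bundle of $L$ over $X$. We first show that
$\mathbf{x}=[E\cup A_0]$, where the map $A_0\to X$ has a lift to $S(L)$ extending the tautological lift on
$\partial E$. Take a representative $M_0$ of $\mathbf{x}$, and a generic section of $L$ with zero set $H_0$. There is
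a $(\tau-L)$-bordism from $H_0$ to $H$. Attach the disc bundle of $L$ over this bordism to $M_0\x[0,1]$, along a
tubular neighborhood of $H_0\x\{1\}$. The new boundary has the required form.

Let $\vartheta$ be an angular connection form on $L_{|H}$, of period one, with $d\vartheta=-\pi^*\omega_H$. The form
$d((|t|^2-1)\vartheta)$ extends over the zero section. It makes $E=\{|t|^2\leq 1/2\}$ a cap, compatible with its
structure.

If $n\geq 3$, let $A'$ be a trivial Liouville cobordism from $Y'=\partial E$ to $\partial E$. If $n=2$, we need $Y'$
to be overtwisted. The open book of $S^3$ with annular page and one negative twist is overtwisted. Attaching Weinstein
handles along the cores of two pages turns it into the standard sphere. This cobordism has $c_1=0$, because the core
has rotation number zero for a framing of the annulus which the twist preserves up to homotopy. Its connected sum with
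$\partial E\x[0,1]$, along an arc, is a Liouville cobordism $A'$ from an overtwisted $Y'$ to $\partial E$. Seen from
$\partial E$, it consists of two $2$-handles attached inside a ball. The lift to $S(L)$ therefore extends over $A'$, and
so does the compatible structure, since $c_1$ vanishes on the handles.

Put $A=(-A'\cup A_0)\sqcup(-R)$, where the sign denotes the opposite structure. This is a cobordism from $m$ copies of $Y$
to $Y'$, and its map lifts to $S(L)$. Doubles bound, so
$$ \mathbf{x}=[E\cup A'\cup A\cup R]. $$
By surgery below the middle dimension in the interior of $A$ \cite[Theorem 1.2]{Wa99}, we may assume that $A\to S(L)$ is
$n$-connected.

Next we make $o(A)=0$ by connected sums, mapping the new summands to a point. For part (1) we use $S^n\x S^n$ and
$S^{n-1}\x S^{n+1}$. This preserves the bordism class, and leaves $A\to S(L)$ $q$-connected with $q=n-1$. For part (2) we
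use $S^n\x S^n$ and the manifold $P_n$ of Lemma \ref{summand}. This preserves the homology class, and leaves the map
$q$-connected with $q=n$. When $n$ is odd, the summands $P_n=S^{2n}$ do not change the manifold. So it still has a
$\tau$-structure representing $\mathbf{x}$.

In both cases Theorem \ref{EM} makes $A$ a Liouville cobordism, inducing the chosen stable complex structure. So
$V=E\cup A'\cup A$ is a cap with border $m$ copies of $Y$. Both $[\omega]$ and $l$ vanish on $A'\cup A$. Since $H$ is
connected, both are multiples of the class dual to $H$. They agree and are nonzero on $H$, so they are equal. Thus $V$ is a
marked cap.

It remains to see that $V\to X$ is $q$-connected. The map $A'\cup A\to S(L)$ is $q$-connected, since $A'$ adds only
$n$-handles. If $q=1$ this is enough. Let $q\geq 2$. The groups $\pi_1(V)$ and $\pi_1(X)$ are the quotients of
$\pi_1(A'\cup A)$ and $\pi_1(S(L))$ by the class of the fibre, so they are isomorphic. Replace $X$ by the disc bundle $D(L)$,
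and consider the map of pairs
$$ (V,A'\cup A)\to(D(L),S(L)), $$
with coefficients in $\Z[\pi_1X]$. By the Thom isomorphism, the map on relative homology in degree $i$ is
$H_{i-2}(H)\to H_{i-2}(X)$. It is bijective for $i<n$ and surjective for $i=n$. The five lemma and the Hurewicz theorem
finish the proof. \hfill$\Box$

\subsection{Homology classes, homotopy types and characteristic classes.}
\mbox{}

\noindent{\bf Proof of Corollary \ref{steenrod}:}
The conditions are necessary, since a symplectic manifold is almost complex and has positive volume. Conversely, represent $A$
by a closed stably almost complex manifold $M\to X$, which we make connected by connected sums. If $n=1$, choose an area form
on $M$ in the class $w$. If $n\geq 2$, apply Theorem \ref{main_thm} to $M$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{subman}:}
Necessity is clear. We use Gromov's theorem (\cite[3.4.2]{Gr86}, \cite[12.1.1]{EMi02}). It says that an embedding of a closed
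symplectic manifold, in codimension at least four, is isotopic to a symplectic embedding if it preserves the symplectic class and
its differential is homotopic through monomorphisms to a symplectic one.

Let $\dim X=2d$, so that $d\geq 2n+1$, and take $g:N\to X$ from Corollary \ref{steenrod}. By general position, $g$ is homotopic
to an embedding in the interior of $X$. The space $U(d)/U(d-n)$ is $2(d-n)$-connected, so there is a symplectic monomorphism
$TN\to g^*TX$. The space of monomorphisms $\R^{2n}\to\R^{2d}$ is $(2d-2n-1)$-connected, so this monomorphism is homotopic to
$dg$. The codimension is at least $2n+2\geq 4$, and Gromov's theorem applies. \hfill$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{simply}:}
Take $f:N\to M$ from Theorem \ref{main_thm}. The kernel of $f_*$ is concentrated in degree $n$. It is free with unimodular
intersection form, and is isomorphic to $\pi_{n+1}(f)$; see \cite{Br72}. Since $n\geq 3$ and $N$ is simply connected, the Whitney
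trick realizes a basis by an embedded handlebody $P_0\subset N$, made of one $0$-handle and some $n$-handles, on which $f$ is
null-homotopic. Its boundary is a homotopy sphere. So $N$ is the topological connected sum of $M_0=N/P_0$ and
$P=P_0/\partial P_0$. The induced map $M_0\to M$ is a homology isomorphism between simply connected spaces. Hence $N\simeq M\# P$.

Let $n$ be odd, and choose $L$ to be a square. Its classifying map $u:M\to\CP^d$ is then zero on mod $2$ cohomology in positive
degrees. By Theorem \ref{precise}(2), $f$ is a normal map representing $\Pi[{\rm id}_M]$. This is the pull-back by $u$ of the degree
one normal map $\Pi[{\rm id}_{\CP^d}]$. So the normal invariant $M\to G/O$ of $f$ factors through $u$. By Sullivan's formula
\cite{RS71}, the Kervaire invariant of $f$ is a sum of characteristic numbers of $M$, each containing the pull-back of a mod $2$ class
of $G/O$ of positive degree. It therefore vanishes. Hence the kernel has a symplectic basis represented by spheres with trivial normal
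bundles \cite{Br72}, and we can take for $P$ a connected sum of copies of $S^n\x S^n$. \hfill$\Box$

\begin{remark} \label{chern}
{\rm Away from finitely many points, the stable tangent bundle of the manifold $N$ of Theorem \ref{main_thm} is the pull-back of $TM$
plus a sum of terms $\nu^{p+1}+\nu^p-\nu-\nu^{p(p+1)}$, one for each operation $\Pi_{k,p}$ used. For $n\geq 3$ this gives, in rational
cohomology,
$$ p_1(N)=f^*\Big(p_1(M)-\sum k^2(p^2-1)(p^2+2p)\,l^2\Big). $$
So the map $f$ constructed here never preserves $p_1$. We do not know whether $M$ itself becomes symplectic after connected sum with
copies of $S^n\x S^n$.}
\end{remark}

\begin{thebibliography}{xxxxxx}

\bibitem[Au97]{Au97} D. Auroux. {\it Asymptotically holomorphic families of symplectic submanifolds}. Geom. Funct. Anal., {\bf 7} (1997).

\bibitem[AGM01]{AGM01} D. Auroux, D. Gayet, J.-P. Mohsen. {\it Symplectic hypersurfaces in the complement of an isotropic submanifold}. Math. Ann., {\bf 321} (2001).

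\bibitem[BV15]{BV15} R. \.{I}. Baykur, J. Van Horn-Morris. {\it Families of contact 3-manifolds with arbitrarily large Stein fillings}. With an appendix by S. Lisi and C. Wendl. J. Diff. Geom., {\bf 101} (2015).

\bibitem[Br72]{Br72} W. Browder. Surgery on Simply-Connected Manifolds. Springer-Verlag (1972).

\bibitem[CMP19]{CMP19} R. Casals, E. Murphy, F. Presas. {\it Geometric criteria for overtwistedness}. J. Amer. Math. Soc., {\bf 32} (2019).

\bibitem[Do96]{Do96} S. K. Donaldson. {\it Symplectic submanifolds and almost-complex geometry}. J. Diff. Geom., {\bf 44} (1996).

\bibitem[EMi02]{EMi02} Y. Eliashberg, N. Mishachev. Introduction to the $h$-Principle. Amer. Math. Soc. (2002).

\bibitem[EMu23]{EMu23} Y. Eliashberg, E. Murphy. {\it Making cobordisms symplectic}. J. Amer. Math. Soc., {\bf 36} (2023). arXiv:1504.06312.

\bibitem[EG22]{EG22} J. B. Etnyre, M. Golla. {\it Symplectic hats}. J. Topol., {\bf 15} (2022).

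\bibitem[FP21]{FP21} J. Fine, D. Panov. {\it Symplectic domination}. Bull. Lond. Math. Soc., {\bf 53} (2021). arXiv:1905.05671.

\bibitem[Gi02]{Gi02} E. Giroux. {\it G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}. Proceedings of the ICM, Beijing, Vol. II (2002).

\bibitem[Go95]{Go95} R. E. Gompf. {\it A new construction of symplectic manifolds}. Ann. of Math., {\bf 142} (1995).

\bibitem[Gr86]{Gr86} M. Gromov. Partial Differential Relations. Springer-Verlag (1986).

\bibitem[IMP00]{IMP00} A. Ibort, D. Mart\'{\i}nez-Torres, F. Presas. {\it On the construction of contact submanifolds with prescribed topology}. J. Diff. Geom., {\bf 56} (2000).

\bibitem[Le05]{Le05} H.-V. L\^e. {\it Realizing homology classes by symplectic submanifolds}. arXiv:math/0505562.

\bibitem[Li08]{Li08} T.-J. Li. {\it Existence of symplectic surfaces}. arXiv:0812.4929.

\bibitem[MT25]{MT25} T. E. Mark, B. Tosun. {\it On Weinstein domains in symplectic manifolds}. arXiv:2512.04278.

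\bibitem[Mo13]{Mo13} J.-P. Mohsen. {\it Transversalit\'e quantitative en g\'eom\'etrie symplectique: sous-vari\'et\'es et hypersurfaces}. arXiv:1307.0837.

\bibitem[Pe72]{Pe72} T. Petrie. {\it Exotic $S^1$ actions on $\CP^3$ and related topics}. Invent. Math., {\bf 17} (1972).

\bibitem[Pr00]{Pr00} F. Presas. {\it Submanifolds of symplectic manifolds with contact border}. arXiv preprint (July 2000).

\bibitem[RS71]{RS71} C. P. Rourke, D. P. Sullivan. {\it On the Kervaire obstruction}. Ann. of Math., {\bf 94} (1971).

\bibitem[Ta94]{Ta94} C. H. Taubes. {\it The Seiberg--Witten invariants and symplectic forms}. Math. Res. Lett., {\bf 1} (1994).

\bibitem[Th67]{Th67} E. Thomas. {\it Complex structures on real vector bundles}. Amer. J. Math., {\bf 89} (1967).

\bibitem[Th76]{Th76} W. P. Thurston. {\it Some simple examples of symplectic manifolds}. Proc. Amer. Math. Soc., {\bf 55} (1976).

\bibitem[Wa99]{Wa99} C. T. C. Wall. Surgery on Compact Manifolds. Second edition. Amer. Math. Soc. (1999).

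\end{thebibliography}
\end{document}
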